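\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\def\al{\alpha}
\def\hal{{\widehat{\al}}}
\def\ga{\gamma}
\def\de{\delta}
\def\la{\lambda}
\def\vep{\varepsilon}
\def\vph{\varphi}
\def\oti{\otimes}
\def\rti{\rtimes}

\begin{document}
\title[Actions on injective von Neumann algebras]
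{Classification of actions of amenable locally compact groups on injective von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L55; Secondary 46L10, 46L40}
\keywords{von Neumann algebra, cocycle conjugacy, continuous core}

\begin{abstract}
We classify all actions of a second countable amenable locally compact group on injective von Neumann algebras of any type, up to cocycle conjugacy after tensoring with the trivial action on the injective II$_\infty$ factor. The complete invariant is the relative commutant of the continuous core in its crossed product. No outerness condition or Rohlin property is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Actions of discrete amenable groups on injective factors are completely understood. The type II case is due to Connes, Jones and Ocneanu \cite{Co-outer,J,Oc}, and the type III case to Katayama, Kawahigashi, Sutherland and Takesaki \cite{ST,KawST,KatST}. The invariants are the Connes--Takesaki module and the characteristic invariant of the subgroup which acts innerly on the continuous core.

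These proofs rest on central sequences, on which a non-discrete group need not act continuously. One remedy is to keep only the equicontinuous sequences. Tomatsu \cite{To} determined how they behave under crossed products, with the classification of continuous actions on injective factors as his motivation. That problem has been solved in several special cases. They include compact abelian groups \cite{JT,KT}, minimal actions of compact groups \cite{MT-min}, Rohlin actions of $\R$ and of abelian groups \cite{MT-Roh,Sh}, and strictly outer actions on the injective II$_1$ factor of amenable groups with a compact open subgroup \cite{Ni}. Recently Houdayer and Marrakchi \cite{HM} classified the flows with full Connes spectrum on that factor.

In this paper we treat all amenable groups, all actions and all types at once. Let $\al$ be an action of $G$ on $M$. The group $G\times\R$ acts on the continuous core $\tM$, and we put
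\[
\cC(\al):=\tM'\cap\big(\tM\rti(G\times\R)\big).
\]
This algebra carries an action and a coaction of $G\times\R$. Theorem \ref{thm:main} says that two actions on injective algebras become cocycle conjugate after tensoring with the trivial action on the injective II$_\infty$ factor if and only if these algebras are equivariantly isomorphic. On infinite factors, and in particular in type III, one may tensor with the injective II$_1$ factor instead. The group itself need not be amenable: it is enough that the action be amenable modulo its inner part. Example \ref{ex:dual} shows that the stabilization cannot be omitted, and that $\cC(\al)$ contains more than the invariants known from discrete groups.

The proof uses no central sequences. From an isomorphism of invariants we construct an equivariant bimodule whose two sides are tied together by an injective algebra. Finite dimensional approximation of that algebra gives an existence lemma and a uniqueness lemma, and an Elliott type intertwining argument finishes the proof. Several ideas are borrowed. The passage from densities to projections is Connes' \cite{Co-inj}. The uniqueness lemma is modelled on Haagerup's $\de$-related unitaries \cite{Ha-new}, with free circular elements as the random coefficients. The idea of combining a relative commutant in a crossed product with averaging over an injective algebra goes back to Haagerup's solution of the injective bicentralizer problem \cite{Ha-bic}.

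\section{Preliminary}

\subsection{Action and crossed product}
All groups are locally compact and second countable, and all von Neumann algebras have separable preduals. We write $R$ for the injective II$_1$ factor and $R_{0,1}=R\oti B(\ell^2)$. Two actions $\al^1,\al^2$ of $H$ on $N_1,N_2$ are \emph{cocycle conjugate}, written $\al^1\cong\al^2$, if there are an isomorphism $\Phi\colon N_1\to N_2$ and a continuous unitary $\al^2$-cocycle $w$ with $\Phi\circ\al^1_h\circ\Phi^{-1}=\Ad w_h\circ\al^2_h$.

Let $\al$ be an action of $H$ on $N\subset B(L^2(N))$ with canonical implementation $u$. Let $\la$ and $\rho$ be the left and right regular representations of $H$. On $L^2(N)\oti L^2(H)$ we put
\[
(\pi_\al(x)\xi)(t)=\al_{t^{-1}}(x)\xi(t),\qquad
\la^\al(h)=1\oti\la(h),\qquad
\rho^\al(h)=u_h\oti\rho(h),
\]
and we abbreviate $\C\oti L^\infty(H)$ to $L^\infty(H)$. The crossed product $N\rti_\al H$ is generated by $\pi_\al(N)$ and $\la^\al(H)$. The dual coaction is given by $\hal(\pi_\al(x))=\pi_\al(x)\oti1$ and $\hal(\la^\al(h))=\la^\al(h)\oti\la(h)$. We use three standard facts \cite{NT}.
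\begin{enumerate}[(C1)]
\item $N\rti_\al H$ is the fixed point algebra of $\Ad\rho^\al$ in $N\oti B(L^2(H))$. Moreover, $\pi_\al(N)=(N\rti_\al H)\cap L^\infty(H)'$, and this is the fixed point algebra of $\hal$.
\item There is an isomorphism from $\hal(N\rti_\al H)\vee(\C\oti L^\infty(H))$ onto $N\oti B(L^2(H))$ sending $\hal(y)$ to $y$ and $1\oti f$ to $1\oti f$.
\item If an algebra with an $H$-action contains a unital copy of $L^\infty(H)$ on which $H$ acts by right translation, then it is generated by this copy and the fixed points.
\end{enumerate}

\begin{defn}
We put $\cC(N,\al):=\pi_\al(N)'\cap(N\rti_\al H)$. This algebra is invariant under $\Ad\la^\al$ and under $\hal$. An \emph{isomorphism} between two such algebras is always required to intertwine both the action and the coaction.
\end{defn}

The isomorphism class of $\cC(N,\al)$ is a cocycle conjugacy invariant. Indeed, a perturbation replaces $\la^\al(h)$ by $\pi_\al(w_h)\la^\al(h)$, and $\pi_\al(w_h)$ commutes with $\cC(N,\al)$ and is fixed by $\hal$. It is also unchanged by tensoring with the trivial action on a factor.

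\subsection{Injectivity and amenability}
An injective von Neumann algebra is generated by an increasing sequence of unital finite dimensional subalgebras, and conversely \cite{Co-inj}, \cite[Chapter XVI]{Ta}. Hence two commuting injective algebras generate an injective algebra. Injectivity passes to commutants and to ranges of conditional expectations.

An action of $H$ on $Y$ is \emph{amenable} if there is a conditional expectation from $L^\infty(H)\oti Y$ onto $Y$ that is equivariant for the diagonal action. This holds if $H$ is amenable, and it holds if $H$ acts amenably on an invariant von Neumann subalgebra of the center $Z(Y)$ \cite{AD,BC}. Applying the expectation to orbit maps gives a conditional expectation from $Y$ onto $Y^H$.

For an action $\al$ on $N$, let $K(\al)$ be the normal subgroup of those $h\in H$ for which $\al_h$ is inner. We call $\al$ \emph{amenable modulo its inner part} if $H/\overline{K(\al)}$ acts amenably on $Z(N)$. Every action of an amenable group has this property.

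\subsection{Continuous core}
The core $\tM$ of $M$ carries a trace $\tau$ and a flow $\theta$ with $\tau\circ\theta_s=e^{-s}\tau$ and $\tM^\theta=M$. Every $\theta$-cocycle is a coboundary, and $\tM$ is injective if $M$ is \cite{CT,Ta}. An action $\al$ of $G$ on $M$ has a canonical extension $\widetilde\al$ to $\tM$ which preserves $\tau$ and commutes with $\theta$ \cite{HS}. We put
\[
\overline\al_{(g,s)}:=\widetilde\al_g\circ\theta_s,\qquad \cC(\al):=\cC(\tM,\overline\al).
\]
If $\al^1\cong\al^2$, then $\overline{\al^1}\cong\overline{\al^2}$. For a semifinite factor $P$, the action associated with $\al\oti\id_P$ is $\overline\al\oti\id_P$.

\section{Main result}

\subsection{Connecting bimodules}
Let $H$ act on $N_1$ and $N_2$. We write $\al$ for either action when no confusion can arise. An \emph{equivariant bimodule} is a separable Hilbert $N_1$--$N_2$-bimodule with a continuous unitary representation $U$ of $H$ such that $U_h(x\xi y)=\al_h(x)(U_h\xi)\al_h(y)$. The left and right actions are denoted by $\ell$ and $r$. The \emph{trivial} equivariant bimodule is $L^2(N)$ with the representation $u$.

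\begin{defn}
An equivariant bimodule $\cH$ is \emph{connecting} if $\ell$ and $r$ are faithful and there is an injective von Neumann algebra $A\subset B(\cH)$, commuting with $\ell(N_1)$, $r(N_2)$ and $U(H)$, such that
\[
\ell(N_1)\vee A=r(N_2)',\qquad r(N_2)\vee A=\ell(N_1)'.
\]
\end{defn}

\begin{lem}\label{lem:conn}
Let $N_1,N_2$ be injective, and let $\al^1$ be amenable modulo its inner part. If $\cC(N_1,\al^1)$ and $\cC(N_2,\al^2)$ are isomorphic, then there is a connecting bimodule.
\end{lem}
\begin{proof}
On $\cK_i:=L^2(N_i)\oti L^2(H)$ we put $N_i^\flat:=N_i'\oti\C$ and
\[
D_i:=\pi_\al(N_i)'\cap\big(N_i\oti B(L^2(H))\big),
\quad\text{so that}\quad D_i'=\pi_\al(N_i)\vee N_i^\flat.
\]
The algebra $D_i$ contains $L^\infty(H)$ and is invariant under $\Ad\rho^\al$. By (C1) and (C3), $D_i=\cC(N_i,\al^i)\vee L^\infty(H)$. By (C2), the given isomorphism extends to an isomorphism $\kappa\colon D_1\to D_2$ which is the identity on $L^\infty(H)$. It intertwines $\Ad\la^\al$ and $\Ad\rho^\al$, as one sees on the generators.

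Let $\cL$ be the commutant of $\{d\oplus\kappa(d)\mid d\in D_1\}$ on $\cK_1\oplus\cK_2$, and let $q_i\in\cL$ be the projection onto $\cK_i$. Then $q_i\cL q_i=D_i'$, and $q_i$ has central support $1$. Hence the left action $\ell$ of $D_1'$ and the right action $r$ of $D_2'$ on
\[
\cH:=q_1L^2(\cL)q_2
\]
are faithful, and each is the commutant of the other. The representations $\la^{\al^1}\oplus\la^{\al^2}$ and $\rho^{\al^1}\oplus\rho^{\al^2}$ induce commuting actions of $H$ on $\cL$ which fix $q_i$. Let $U$ and $V$ be their canonical implementations, restricted to $\cH$. We let $N_i$ act on $\cH$ through $\pi_\al$. Then $(\cH,U)$ is an equivariant bimodule. Put
\[
A_0:=\ell(N_1^\flat)\vee r(N_2^\flat),\qquad A:=A_0\vee V(H)''.
\]
Since $\la^\al$ commutes with $N_i^\flat$ and $\rho^\al$ commutes with $\pi_\al(N_i)$, the algebra $A$ commutes with $U$ and with both module actions.

An operator commuting with $\ell(\pi_\al(N_1))\vee A$ commutes with $\ell(D_1')$, so it equals $r(a)$ for some $a\in D_2'$. This $a$ commutes with $N_2^\flat$ and $\rho^\al(H)$, so it lies in $N_2\rti_\al H$. It also commutes with $L^\infty(H)\subset D_2$, so $a\in\pi_\al(N_2)$ by (C1). This proves the first equality in the definition. The second follows by symmetry.

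It remains to show that $A$ is injective. We first check that $V_k\in A_0$ for $k\in K(\al^1)$. Write $\al^1_k=\Ad a_1$ and put $d:=a_1\oti\rho(k)\in D_1$. Then $\kappa(d)(1\oti\rho(k))^*$ commutes with $L^\infty(H)$ and with $\la^\al(H)$. Hence $\kappa(d)=a_2\oti\rho(k)$ for a unitary $a_2\in N_2$. Both $a_i\oti\rho(k)$ and $\rho^{\al^i}(k)$ commute with $\pi_\al(N_i)$, so $b_i:=a_i^*u_k\oti1$ does too. Slicing the second leg shows that $b_i\in N_i^\flat$. Now
\[
\rho^{\al^1}(k)\oplus\rho^{\al^2}(k)=(d\oplus\kappa(d))(b_1\oplus b_2).
\]
Thus $k$ acts on $\cL$ by $\Ad(b_1\oplus b_2)$, and $V_k=\ell(b_1)r(b_2^*)\in A_0$.

Therefore $\Ad V$ defines an action of $H/\overline{K(\al^1)}$ on the injective algebra $A_0'$. On the central subalgebra $\ell(Z(N_1)\oti\C)$ it is the given amenable action. So its fixed point algebra $A'$ is injective, and hence so is $A$.
\end{proof}

\subsection{Tracial vectors}
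Fix a continuous homomorphism $\chi\colon H\to\R_{>0}$. A \emph{$\chi$-system} is an action $\al$ of $H$ on an algebra with a faithful normal semifinite trace $\tau$ such that $\tau\circ\al_h=\chi(h)\tau$. Throughout this subsection, $N_1^\circ$ and $N_2^\circ$ are $\chi$-systems with a connecting bimodule $(\cH^\circ,A^\circ)$. They need not be injective.

We put $N_i:=N_i^\circ\oti R_{0,1}$, with the trivial action on $R_{0,1}$, and
\[
\cH:=\cH^\circ\oti L^2(R_{0,1})\oti L^2(R_{0,1}).
\]
The copy of $R_{0,1}$ in $N_1$ acts on the second leg from the left, and that in $N_2$ acts on the third leg from the right. Then $\cH$ is connecting, with $A=A^\circ\oti R_{0,1}'\oti R_{0,1}$. We identify $N_1$ with $\ell(N_1)$ and write
\[
B:=r(N_2)'=B^\natural\oti R_{0,1},\qquad A^\natural:=A^\circ\oti R_{0,1}'\subset B^\natural,
\]
where $B^\natural$ acts on the first two legs. We have
\begin{equation}\label{eq:B}
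B=N_1\vee A,\qquad (A^\natural)'\cap B^\natural=N_1.
\end{equation}
The conjugate bimodule $\overline\cH$ has the same form with the indices exchanged, so everything below applies to it as well.

An element of $Z(N_1)$ commutes with $N_1\vee A$, so it lies in $r(N_2)$. It also commutes with $r(N_2)$. By this and symmetry, $Z(N_1)$ and $Z(N_2)$ act on $\cH$ as one and the same algebra $Z$.

Since $R_{0,1}\cong R_{0,1}\oti R$, we can write $N_i=N_i^{(0)}\oti R$, where $N_i^{(0)}$ is of type II$_\infty$ and $H$ acts trivially on $R$. Fix a faithful normal state $\mu$ on $Z$ and projections $e_i\in N_i^{(0)}$ with
\[
\tau(e_iz)=\mu(z),\qquad z\in Z.
\]
They have trace $1$ and central support $1$.

For a vector $\xi$ in an equivariant bimodule we put $\ga_h(\xi):=\chi(h)^{1/2}U_h\xi$. On $L^2(N_i,\tau)$ this is $\al_h$. Let $\cB$ be the commutant of the right action of $N_2$ on $\cH\oplus L^2(N_2)$. Its diagonal corners are $B$ and $N_2$, and its center is $Z$. The trace of $N_2$ extends uniquely to a trace $\Tr$ on $\cB$. By uniqueness, the action $\ga:=\Ad(U\oplus u)$ on $\cB$ scales $\Tr$ by $\chi$. The bimodule $\cH$ is an off-diagonal corner of $L^2(\cB,\Tr)$, and the two meanings of $\ga$ agree on it. In the same way $L^2(B,\Tr)$ is an equivariant $N_1$--$N_1$-bimodule.

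Put $dm(h):=\chi(h)^{-1}dh$, where $dh$ is a left Haar measure, and
\[
\cE_i(h):=e_iL^2(N_i)\al_h(e_i),\qquad \cE_i:=\int_H^\oplus\cE_i(h)\,dm(h).
\]
A section $x\in\cE_i$ is called \emph{bounded} if it has compact support and $\sup_h\|x(h)\|<\infty$ in operator norm. Bounded sections are dense in $\cE_i$.

A vector $\xi$ in an equivariant $N_i$--$N_j$-bimodule is \emph{tracial} if
\[
\|x\xi\|=\|xe_i\|_2,\qquad\|\xi y\|=\|e_jy\|_2\qquad(x\in N_i,\ y\in N_j).
\]
Then $L_\xi\colon y\mapsto\xi y$ is a partial isometry on $L^2(N_j)$ with initial projection $e_j$. We define contractions
\[
T_h^\xi\colon\cE_i(h)\to\cE_j(h),\quad T^\xi_hx:=L_\xi^*(x\ga_h(\xi)),
\qquad T^\xi:=\int_H^\oplus T_h^\xi\,dm(h).
\]
If $x\in e_iN_i\al_h(e_i)$, then $y:=T^\xi_hx=L_\xi^*xL_{\ga_h(\xi)}$ belongs to $N_j$, and $\|y\|\le\|x\|$. Expanding the squares gives
\begin{equation}\label{eq:defect}
\|x\ga_h(\xi)-\xi y\|^2=\|x\|_2^2-\|y\|_2^2=\|x^*\xi-\ga_h(\xi)y^*\|^2.
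\end{equation}
The first equality holds for all $x\in\cE_i(h)$. We also need the following rules.
\begin{enumerate}[(T1)]
\item $T^{\overline\xi}=(T^\xi)^*$.
\item A unitary $v\in e_jN_je_j$ is a tracial vector of $L^2(N_j)$. The operator $T^v$ is unitary, $T_h^vx=v^*x\al_h(v)$, and $T^{\xi v}=T^vT^\xi$.
\item If $\xi,\eta\in\cH$ are tracial, then $\zeta:=L_\xi L_\eta^*\in L^2(B)$ is tracial, and $T^\zeta=T^{\overline\eta}T^\xi$.
\end{enumerate}
The first two are immediate. For (T3), regard $\xi$ and $\eta$ as partial isometries of $\cB$ with initial projection $e_2$. Then $\zeta\zeta^*=\xi\xi^*$, $\zeta^*\zeta=\eta\eta^*$, and
\[
\langle T_h^\xi x,T_h^\eta x'\rangle=\Tr\big(x'^*\eta\xi^*x\ga_h(\xi\eta^*)\big)=\langle x\ga_h(\zeta),\zeta x'\rangle .
\]

\begin{lem}[Existence]\label{lem:exist}
There are tracial vectors $\xi_n\in\cH$ such that $\|T^{\xi_n}x\|\to\|x\|$ for all $x\in\cE_1$.
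\end{lem}
\begin{proof}
Write $\Tr|_B=\Tr^\natural\oti\mathrm{tr}$. Extend the state $\tau(e_1\,\cdot)$ of $N_1$ to a normal state $\Tr^\natural(k\,\cdot)$ of $B^\natural$. Let $(A_n)$ be an increasing generating sequence of finite dimensional subalgebras of $A^\natural$, and let $E_n\colon B^\natural\to A_n'\cap B^\natural$ be the average over the unitary group of $A_n$. The map $E_n$ preserves the trace, is $N_1$-bimodular and commutes with $\ga$. By \eqref{eq:B}, the algebras $A_n'\cap B^\natural$ decrease to $N_1$. Weak compactness of unit balls therefore gives
\begin{equation}\label{eq:rev}
\|\omega\circ E_n\|=\|\omega|_{A_n'\cap B^\natural}\|\longrightarrow\|\omega|_{N_1}\|,\qquad\omega\in B^\natural_*.
\end{equation}

Put $k_n:=E_n(k)$. Let $h\in H$, and let $x\in e_1N_1\al_h(e_1)$ be a contraction. For $a\in N_1$,
\[
\Tr^\natural(x\ga_h(k)a)=\chi(h)\tau\big(e_1\al_h^{-1}(ax)\big)=\tau(xa)=\Tr^\natural(kxa).
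\]
By \eqref{eq:rev}, $\|x\ga_h(k_n)-k_nx\|_1\to0$.

Embed $L^\infty(0,\infty)$ into $R_{0,1}$ so that $\mathrm{tr}$ restricts to Lebesgue measure. Let $p_n\in B$ be the projection given by the function $t\mapsto1_{(t,\infty)}(k_n)$. Then
\begin{equation}\label{eq:pn}
\Tr(p_na)=\Tr^\natural(k_na)=\tau(e_1a),\qquad a\in N_1.
\end{equation}
We claim that $\|x\ga_h(p_n)-p_nx\|_2\to0$. Consider
\[
\mathbf k=\diag(k_n,\ga_h(k_n)),\qquad\mathbf p=\diag(p_n,\ga_h(p_n)),\qquad
\mathbf x=\begin{pmatrix}0&x\\x^*&0\end{pmatrix},
\]
and the unitary $\mathbf w=(\mathbf x-i)(\mathbf x+i)^{-1}$. The identity
\[
[\,\cdot\,,\mathbf w]=2i(\mathbf x+i)^{-1}[\,\cdot\,,\mathbf x](\mathbf x+i)^{-1}
\]
gives $\|[\mathbf k,\mathbf w]\|_1\le2\|[\mathbf k,\mathbf x]\|_1\to0$ and $\|[\mathbf p,\mathbf x]\|_2\le\|[\mathbf p,\mathbf w]\|_2$. Connes' inequality \cite[Lemma 1.2.6]{Co-inj} and the Powers--St{\o}rmer inequality give, for positive integrable $a$ and $b$,
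\[
\int_0^\infty\|1_{(t,\infty)}(a)-1_{(t,\infty)}(b)\|_2^2\,dt\le\|a-b\|_1^{1/2}\big(\|a\|_1^{1/2}+\|b\|_1^{1/2}\big).
\]
Taking $a=\mathbf k$ and $b=\mathbf w\mathbf k\mathbf w^*$ proves the claim.

By \eqref{eq:pn}, $\Tr(p_nz)=\mu(z)=\Tr(e_2z)$ for $z\in Z$. So there is $\xi_n\in\cB$ with $\xi_n\xi_n^*=p_n$ and $\xi_n^*\xi_n=e_2$. It is a tracial vector of $\cH$, again by \eqref{eq:pn}. We have $\|T_h^{\xi_n}x\|_2=\|p_nx\ga_h(p_n)\|_2$ and $\|p_nx\|_2=\|x\|_2$. The claim thus gives $\|T_h^{\xi_n}x\|_2\to\|x\|_2$. The lemma follows by dominated convergence and density of the bounded sections.
\end{proof}

The next lemma compares $L^2(B)$ with the trivial bimodule. Its first step is the martingale theorem for the geometric mean of Pusz and Woronowicz \cite{PW}, whose short proof we include.

\begin{lem}\label{lem:mart}
There is a dense set of vectors $\zeta\in L^2(B)$ with the following property. There are vectors $\zeta_n$, each in a finite direct sum of copies of the trivial equivariant bimodule $L^2(N_1)$, such that $\|\zeta_n\|=\|\zeta\|$ and
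\[
\langle xU_h\zeta_ny,\zeta_n\rangle\to\langle xU_h\zeta y,\zeta\rangle,\qquad x,y\in N_1,\ h\in H,
\]
and such that the functionals $\langle\,\cdot\,\zeta_n,\zeta_n\rangle$ and $\langle\zeta_n\,\cdot\,,\zeta_n\rangle$ on $N_1$ converge in norm.
\end{lem}
\begin{proof}
Let $(A_n)$ be an increasing generating sequence of finite dimensional subalgebras of $A$. The algebras $B_n:=N_1\vee A_n$ are $\ga$-invariant, and they increase to $B$ by \eqref{eq:B}. Each $B_n$ is a finite direct sum of matrix algebras over algebras $N_1z$, where $z$ is an invariant central projection, and $H$ acts trivially on the matrices. Hence $L^2(B_n)$ embeds equivariantly into a finite direct sum of copies of $L^2(N_1)$.

Let $\vph,\psi$ be faithful normal states on $B$, with restrictions $\vph_n,\psi_n$ to $B_n$. Let $\Delta$ be the relative modular operator, so that $\Delta^{1/2}b\vph^{1/2}=\psi^{1/2}b$. We have $\Delta^{1/2}=\pi^{-1}\int_0^\infty\Delta(t+\Delta)^{-1}t^{-1/2}\,dt$, and $B\vph^{1/2}$ is a core for $\Delta^{1/2}$. Therefore
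\[
\langle b\vph^{1/2},\psi^{1/2}b\rangle=\frac1\pi\int_0^\infty\inf_{a\in B}\Big\{\vph\big((b-a)^*(b-a)\big)+t^{-1}\psi(aa^*)\Big\}\frac{dt}{\sqrt t}.
\]
The same formula holds in $B_n$. By the Kaplansky density theorem, the infimum over $B_n$ decreases to the infimum over $B$. Monotone convergence and polarization give
\begin{equation}\label{eq:mart}
\langle b\vph_n^{1/2}b',\psi_n^{1/2}\rangle\to\langle b\vph^{1/2}b',\psi^{1/2}\rangle,\qquad b,b'\in\textstyle\bigcup_jB_j.
\end{equation}

Now take $\zeta=b\psi^{1/2}$ with $b\in\bigcup_jB_j$. Such vectors are dense. For large $n$ put $\zeta_n=b\psi_n^{1/2}\in L^2(B_n)$. With $\vph=\psi\circ\ga_h^{-1}$ we have
\[
\langle xU_h\zeta_ny,\zeta_n\rangle=\langle b^*x\ga_h(b)\vph_n^{1/2}y,\psi_n^{1/2}\rangle,
\]
so the required convergence follows from \eqref{eq:mart}. In particular, the two functionals converge weakly in $(N_1)_*$. By Mazur's theorem, suitable convex combinations of the tails of the sequence converge in norm. These combinations are realized by weighted direct sums of the $\zeta_n$.
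\end{proof}

\begin{lem}[Uniqueness]\label{lem:uniq}
Let $F\subset\cE_1$ be a finite set of bounded sections, and let $\vep>0$. There is $\de=\de(F,\vep)>0$ with the following property. If $\zeta\in L^2(B)$ is tracial and $\|x\|^2-\|T^\zeta x\|^2<\de$ for all $x\in F$, then there is a unitary $v\in e_1N_1e_1$ with $\|T^\zeta x-T^vx\|<\vep$ for all $x\in F$.
\end{lem}
\begin{proof}
We drop the index $1$. We may assume that $\|x(h)\|\le1$ for $x\in F$, and that all $x\in F$ are supported in a compact set $\Omega$. Choose $\vep_0>0$ with
\[
\vep_0\int_\Omega(1+\chi^{1/2})^2\,dm<(\vep/3)^2.
\]
Choose $c>0$ so that the quarter circle law gives $[0,c]$ mass less than $\vep_0$. Finally choose $\de>0$ with $\sqrt{2\de}/c<\vep/3$.

Let $\zeta$ be as in the statement. For $x\in F$ put $y:=T^\zeta x$. For a vector $\xi$ in any equivariant $N$--$N$-bimodule put
\[
d_x(\xi):=\int_H\Big(\|x(h)\ga_h(\xi)-\xi y(h)\|^2+\|x(h)^*\xi-\ga_h(\xi)y(h)^*\|^2\Big)\,dm(h).
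\]
Then $d_x^{1/2}$ is dominated by a constant multiple of the norm, and $d_x(\zeta)<2\de$ by \eqref{eq:defect}.

\emph{Step 1.} Let $\eta>0$. We find a finite family $\mathbf a=(a_j)$ in $eNe$ with
\begin{equation}\label{eq:family}
\sum_ja_ja_j^*\le e,\quad\sum_ja_j^*a_j\le e,\quad\sum_j\|a_j\|_2^2>1-\eta,\quad d_x(\mathbf a)<2\de
\end{equation}
for all $x\in F$.

Apply Lemma \ref{lem:mart} to a vector close to $\zeta$, and use dominated convergence. We obtain finite families $(a_j)$ in $L^2(N)$ for which $d_x(\mathbf a)$ is arbitrarily close to $d_x(\zeta)$, and for which $s:=\sum a_ja_j^*$ and $t:=\sum a_j^*a_j$ are arbitrarily close to $e$ in $L^1(N)$. Replacing $a_j$ by $ea_je$ preserves these properties. Now replace $a_j$ by $ga_jg'$, where $g=\max(1,s)^{-1/2}$ and $g'=\max(1,t)^{-1/2}$. This ensures the first two inequalities of \eqref{eq:family}. Moreover,
\[
\sum_j\|a_j-ga_jg'\|_2^2\le2\tau((1-g)^2s)+2\tau((1-g')^2t)\le2\|s-e\|_1+2\|t-e\|_1,
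\]
so the other two inequalities can be arranged as well.

Write $R=M_{2^n}(\C)\oti R_n$, with the matrix algebras increasing to $R$. Apply the trace preserving expectation onto $N^{(n)}:=N^{(0)}\oti M_{2^n}(\C)$ to all $a_j$, $x(h)$ and $y(h)$. For large $n$ this preserves \eqref{eq:family} and moves each $x$ and $y$ by less than $\vep/6$ in $\cE$. It therefore suffices to assume that all these elements lie in $N^{(n)}$, and to find $v$ with $\|T^vx-y\|<2\vep/3$.

\emph{Step 2.} Let $(c_j)$ be a free family of standard circular elements. The trace of the $k$-th power of $|\sum a_j\oti c_j|^2$ is a sum over the non-crossing pairings of $2k$ points. Each term is the trace of an element built from $e$ by products and by $k$ applications of the maps $b\mapsto\sum a_j^*ba_j$ and $b\mapsto\sum a_jba_j^*$. These maps are contractive for $\|\cdot\|$ and for $\|\cdot\|_1$, and they move $e$ by less than $\eta$ in $L^1$. So each term is within $k\eta$ of $1$. Thus the moments tend to the Catalan numbers as $\eta\to0$, uniformly in the size of the family.

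By Voiculescu's theorem \cite{Vo}, finitely many $*$-moments of $(c_j)$ can be approximated by those of elements $c_j'\in R_n$. We choose $\eta$ small and the approximation good, and put $X:=\sum a_j\oti c_j'\in eNe$. The distribution of $|X|$ in $eNe$ is then weakly close to the quarter circle law. The $c_j'$ are almost orthonormal, fixed by $H$, and commute with $N^{(n)}$. Hence we may assume that
\[
\tau\big(e\,1_{[0,c]}(|X|)\big)<\vep_0,\qquad d_x(X)<2\de\quad(x\in F).
\]

\emph{Step 3.} Write $X=v|X|$ with $v$ a unitary of the finite algebra $eNe$. Put $f(t):=\max(-1,\min(1,t/c))$ and $Y:=vf(|X|)$. Then $\|v-Y\|_2^2<\vep_0$. Let
\[
\mathbf X=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad\mathbf w=\diag(x(h),y(h)).
\]
The integrand of $d_x(X)$ is $\|\mathbf w\al_h(\mathbf X)-\mathbf X\mathbf w\|_2^2$. Left multiplication by $\mathbf X$ and right multiplication by $\al_h(\mathbf X)$ are commuting self-adjoint operators on $L^2$, and $f$ is $c^{-1}$-Lipschitz. Hence
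\[
\|\mathbf w\al_h(f(\mathbf X))-f(\mathbf X)\mathbf w\|_2\le c^{-1}\|\mathbf w\al_h(\mathbf X)-\mathbf X\mathbf w\|_2.
\]
The upper right entry of $f(\mathbf X)$ is $Y$. We conclude that
\begin{align*}
\|T^vx-y\|&=\Big(\int_\Omega\|x(h)\al_h(v)-vy(h)\|_2^2\,dm\Big)^{1/2}\\
&\le\frac{\sqrt{2\de}}c+\Big(\vep_0\int_\Omega(1+\chi^{1/2})^2\,dm\Big)^{1/2}<\frac{2\vep}3.\qedhere
\end{align*}
\end{proof}

\subsection{Main results}

\begin{thm}\label{thm:conn}
If two $\chi$-systems $(N_1^\circ,\al^1)$ and $(N_2^\circ,\al^2)$ have a connecting bimodule, then $\al^1\oti\id_{R_{0,1}}\cong\al^2\oti\id_{R_{0,1}}$.
\end{thm}
\begin{proof}
We keep the notation of the previous subsection. We construct operators $S_n=T^{\xi_n}$ and finite sets $F_n$ of bounded sections. For odd $n$, $\xi_n$ is a tracial vector of $\cH$ and $F_n\subset\cE_1$. For even $n$, $\xi_n$ is a tracial vector of $\overline\cH$ and $F_n\subset\cE_2$. We require that $F_n\subset F_{n+2}$, that $S_nF_n\subset F_{n+1}$, that $\bigcup F_{2n-1}$ and $\bigcup F_{2n}$ be dense, and that for $x\in F_n$,
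\begin{equation}\label{eq:int}
\|x\|^2-\|S_nx\|^2<\de(F_n,2^{-n}),\qquad\|S_{n+1}S_nx-x\|<2^{-n}.
\end{equation}

Lemma \ref{lem:exist} provides $S_1$. Suppose that $F_n$ and $S_n$ have been chosen, say with $n$ odd. Choose $F_{n+1}$ containing $F_{n-1}$, $S_nF_n$ and the first $n$ terms of a fixed dense sequence of bounded sections. By Lemma \ref{lem:exist} for $\overline\cH$, there is a tracial $\eta\in\overline\cH$ such that
\begin{align*}
\|x\|^2-\|T^\eta S_nx\|^2&<\de(F_n,2^{-n})&&(x\in F_n),\\
\|x\|^2-\|T^\eta x\|^2&<\de(F_{n+1},2^{-n-1})&&(x\in F_{n+1}).
\end{align*}
By (T3) and Lemma \ref{lem:uniq}, there is a unitary $v\in e_1N_1e_1$ with $\|T^\eta S_nx-T^vx\|<2^{-n}$ for $x\in F_n$. Put $\xi_{n+1}:=\eta v^*$. Then $S_{n+1}=(T^v)^{-1}T^\eta$ by (T2), and the induction continues.

By \eqref{eq:int}, $\|S_{n+2}x-S_nx\|<2^{-n}+2^{-n-1}$ for $x\in F_n$. So the odd and the even terms converge strongly to mutually inverse contractions. Hence $S:=\lim S_{2n-1}\colon\cE_1\to\cE_2$ is unitary, and $S^*=\lim S_{2n}$.

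It remains to extract a cocycle conjugacy from $S$. Put
\[
\widehat\cE_i:=\int_H^\oplus L^2(N_i)\al_g(e_i)\,dm(g).
\]
The algebra $N_i$ acts faithfully on this space by left multiplication, and $\cE_i=e_i\widehat\cE_i$. The formula $(\Lambda_hb)(g):=\al_h(b(h^{-1}g))$ defines a continuous unitary representation of $H$ which implements $\al$.

Let $x\in e_1N_1\al_h(e_1)$ and $b\in\cE_1$, and let $\xi\in\cH$ be tracial. At the point $hg$, the section $T^\xi x\Lambda_hb-(T_h^\xi x)\Lambda_hT^\xi b$ has the value
\[
L_\xi^*\,x\,\ga_h\big(b(g)\ga_g(\xi)-\xi\,T_g^\xi b(g)\big).
\]
By \eqref{eq:defect}, the square of its norm in $\cE_2$ is at most $\|x\|^2(\|b\|^2-\|T^\xi b\|^2)$. Taking $\xi=\xi_{2n-1}$, we see that $Sx\Lambda_hS^*$ is the strong limit of the bounded sequence $(T_h^{\xi_{2n-1}}x)\Lambda_h$ on $\cE_2$. So it belongs to $e_2N_2\Lambda_he_2$. The same argument applies to $S^*$, and therefore
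\begin{equation}\label{eq:bundle}
S(e_1N_1\Lambda_he_1)S^*=e_2N_2\Lambda_he_2,\qquad h\in H.
\end{equation}

Since $N_i$ is of type II$_\infty$ and $e_i$ is finite with central support $1$, there are $v_{i,j}\in N_i$, $j\ge1$, with $v_{i,j}^*v_{i,j}=e_i$ and $\sum_jv_{i,j}v_{i,j}^*=1$. The operator $W:=\sum_jv_{2,j}Sv_{1,j}^*$ is a unitary from $\widehat\cE_1$ onto $\widehat\cE_2$. Applying \eqref{eq:bundle} to matrix entries gives $WN_1\Lambda_hW^*=N_2\Lambda_h$. Thus $\Phi:=\Ad W$ maps $N_1$ onto $N_2$, and $w_h:=W\Lambda_hW^*\Lambda_h^*$ is a continuous unitary cocycle in $N_2$. By construction, $\Phi\circ\al_h\circ\Phi^{-1}=\Ad w_h\circ\al_h$.
\end{proof}

We can now prove the classification theorem.

\begin{thm}\label{thm:main}
Let $\al^1$ and $\al^2$ be actions of a second countable locally compact group $G$ on injective von Neumann algebras $M_1$ and $M_2$ with separable preduals. Suppose that $G$ is amenable or, more generally, that $\overline{\al^1}$ is amenable modulo its inner part. Then the following are equivalent.
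\begin{enumerate}
\item $\al^1\oti\id_{R_{0,1}}\cong\al^2\oti\id_{R_{0,1}}$.
\item $\al^1\oti\id_P\cong\al^2\oti\id_P$ for some semifinite factor $P$.
\item $\cC(\al^1)$ and $\cC(\al^2)$ are isomorphic.
\end{enumerate}
If $M_1$ and $M_2$ are both properly infinite, or both finite factors, then these conditions are also equivalent to $\al^1\oti\id_R\cong\al^2\oti\id_R$.
\end{thm}
\begin{proof}
The implication (1)$\Rightarrow$(2) is trivial, and (2)$\Rightarrow$(3) was observed in Section 2.

Assume (3). Put $H=G\times\R$ and $\chi(g,s)=e^{-s}$. The cores $\tM_i$ are injective $\chi$-systems. By Lemma \ref{lem:conn} and Theorem \ref{thm:conn}, there is a cocycle conjugacy $(\Phi,w)$ between the $H$-actions on $\tM_1\oti R_{0,1}$ and $\tM_2\oti R_{0,1}$. The restriction of $w$ to $\R$ is a $\theta$-cocycle, hence a coboundary. After composing $\Phi$ with an inner automorphism, we may assume that $w_{(e,s)}=1$ for all $s$. Then $\Phi$ maps the $\theta$-fixed point algebra $M_1\oti R_{0,1}$ onto $M_2\oti R_{0,1}$. The cocycle identity gives $\theta_s(w_{(g,0)})=w_{(g,s)}=w_{(g,0)}$, so $w_{(g,0)}\in M_2\oti R_{0,1}$. This proves (1).

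For the last assertion it suffices to deduce $\al^1\oti\id_R\cong\al^2\oti\id_R$ from (1). Let $f=1\oti e_{11}\in(M_i\oti R)\oti B(\ell^2)$, and write $\beta^i=\al^i\oti\id_{R_{0,1}}$. If $M_i$ is properly infinite, take $a$ with $a^*a=f$ and $aa^*=1$. Then $\Ad a$ conjugates $\al^i\oti\id_R$ to the perturbation of $\beta^i$ by the cocycle $a\beta^i_g(a^*)$, and we are done.

If both $M_i$ are finite factors, compose the cocycle conjugacy in (1) with a trace scaling automorphism of $R_{0,1}$ so that it preserves the traces. Then compose it with an inner automorphism so that it maps $f$ to $f$. The cocycle now commutes with $f$, and we cut down by $f$.
\end{proof}

In particular, the actions of an amenable group on injective type III factors which absorb $\id_R$ are classified up to cocycle conjugacy by $\cC(\al)$.

\section{Applications}

\subsection{Module and characteristic invariant}
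Let $\al$ be an action of $G$ on $M$. Put $H=G\times\R$, $K=K(\overline\al)$ and $Z=Z(\tM)$, and write $\hal$ for the coaction on $\cC(\al)$. Let $\widetilde K$ be the group of unitaries $c\in\cC(\al)$ such that $\hal(c)=c\oti\la(k)$ for some $k=:\partial c\in H$. By (C1), these are the elements $\pi_{\overline\al}(a)^*\la^{\overline\al}(k)$ with $\overline\al_k=\Ad a$. Thus we have an $H$-equivariant extension
\[
1\to U(Z)\to\widetilde K\xrightarrow{\ \partial\ }K\to1,
\]
and $\widetilde K$ is a Polish group in the strong topology. This extension is the \emph{characteristic invariant} of $\al$. We call $\al$ \emph{regular} if $K$ is closed and $\widetilde K$ generates $\cC(\al)$. For regular actions, the classification takes the form it has for discrete groups in \cite{KatST}.

\begin{thm}
Let $\al^1$ and $\al^2$ be regular actions of an amenable group $G$ on injective von Neumann algebras. Then $\al^1\oti\id_{R_{0,1}}\cong\al^2\oti\id_{R_{0,1}}$ if and only if $K_1=K_2$ and there is an $H$-equivariant isomorphism of topological groups $\widetilde K_1\to\widetilde K_2$ which covers the identity and restricts on $U(Z_1)$ to a $*$-isomorphism $Z_1\to Z_2$.
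\end{thm}
\begin{proof}
The extension is defined in terms of $\cC(\al)$, so the condition is necessary.

For the converse, note that $\cC(\al)$ is isomorphic, through $\hal$, to the algebra generated by the unitaries $c\oti\la(\partial c)$, $c\in\widetilde K$. Since $K$ is closed, $\la|_K$ is a multiple of the regular representation of $K$, and we may replace $\la$ by the latter. Take a Borel section $\sigma\colon K\to\widetilde K$, and conjugate by the multiplication operator $l\mapsto\sigma(l)^*$. For $\partial c=k$, the generator $c\oti\la(k)$ becomes the operator
\[
\xi\mapsto\Big(l\mapsto\sigma(l)^{-1}c\,\sigma(k^{-1}l)\,\xi(k^{-1}l)\Big).
\]
It lies in $Z\oti B(L^2(K))$ and depends only on the extension and the section. Hence the given isomorphism $\widetilde K_1\to\widetilde K_2$ extends to a $*$-isomorphism $\cC(\al^1)\to\cC(\al^2)$. It intertwines the actions and the coactions on the generators, so Theorem \ref{thm:main} applies.
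\end{proof}

When $\cC(\al)=Z(\tM)$, the only invariant left is the action of $G\times\R$ on $Z(\tM)$, that is, the flow of weights together with the module. For the trivial group this equality is the relative commutant theorem of Connes and Takesaki \cite{CT}. In that case we recover the classification of the factors $M\oti R$, for $M$ injective of type III, by their flows of weights, including Haagerup's uniqueness theorem \cite{Ha-bic}.

\subsection{Actions which are not regular}

\begin{exam}\label{ex:dual}
Take a free weakly mixing probability preserving flow on $X$. Let $\al$ be the dual action of $G=\R$ on the injective II$_\infty$ factor $M=L^\infty(X)\rti\R$. If $\al_g=\Ad a$, then $a$ commutes with the maximal abelian subalgebra $L^\infty(X)$, so it is an eigenfunction of the flow. Hence $\al_g$ is outer for $g\ne0$, and $K$ is trivial.

On the other hand, $M\rti_\al G\cong L^\infty(X)\oti B(L^2(\R))$. Since $\al$ preserves the trace,
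\[
\cC(\al)=\big(M'\cap(M\rti_\al G)\big)\oti L^\infty(\R),
\]
and this contains $L^\infty(X)$, on which the coaction is the original flow. So $\al$ is not regular, and $\cC(\al)$ records dynamics which the module and the characteristic invariant do not detect.

The actions $\al$ and $\al\oti\id_R$ act on isomorphic factors and have the same invariant. They are not cocycle conjugate, because their crossed products are of type I and of type II respectively. Thus the stabilization in Theorem \ref{thm:main} is necessary.
\end{exam}

\begin{rem}
We have not given an abstract description of the algebras which occur as $\cC(\al)$. Nor have we determined how many cocycle conjugacy classes not absorbing $\id_R$ can share one invariant.
\end{rem}

\end{document}
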